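\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\H{\mathcal H}
\def\Q{\mathcal Q}
\def\diam{\operatorname{diam}}
\def\Lip{\operatorname{Lip}}
\def\Re{\operatorname{Re}}

\title{Hausdorff dimension characterizes the removable sets for H\"older continuous quasiregular mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact set $E\subset\R^n$, $n\geq2$, is removable for $\alpha$-H\"older continuous quasiregular mappings if and only if $\dim E\leq n\alpha$. On every set of larger dimension we build a singular mapping whose distortion is bounded by a power of $(\dim E-n\alpha)^{-1}$. In the plane we also fix the distortion $K=\frac{1+k}{1-k}$, and show that the supremum of the dimensions of removable sets lies below Dol\v zenko's exponent $1+\alpha$ by an amount comparable to $k^2$.
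\end{abstract}

\section{Introduction}

Fix $n\geq2$ and $\alpha\in(0,1)$. We write $f\in\Lip_\alpha(\R^n)$ if $f:\R^n\to\R^n$ satisfies $|f(x)-f(y)|\leq C|x-y|^\alpha$ for $|x-y|<1$. A continuous mapping $f\in W^{1,n}_{loc}(\Omega,\R^n)$ is \emph{$K$-quasiregular} if
$$|Df(x)|^n\leq K\,Jf(x)\qquad\text{for almost every }x\in\Omega.$$
In the plane this is a Beltrami equation $\overline\partial f=\mu\,\partial f$ with $|\mu|\leq k=\frac{K-1}{K+1}$, and $K=1$ gives the holomorphic functions. A compact set $E$ is \emph{removable} for $\alpha$-H\"older continuous $K$-quasiregular mappings if every $f\in\Lip_\alpha(\R^n)$ which is $K$-quasiregular off $E$ is $K$-quasiregular on $\R^n$. When this holds for every $K$, we omit the letter $K$.

The model result is Dol\v zenko's theorem \cite{Do}: for holomorphic functions, $E$ is removable exactly when $\H^{1+\alpha}(E)=0$. It says that small sets are removable, and also that \emph{all} other sets are not. The first half is well understood for quasiregular mappings. After work of Koskela and Martio \cite{KM} and of Kilpel\"ainen and Zhong \cite{KZ}, Clop \cite{C1} deduced from Astala's distortion theorem \cite{A} that a planar set is removable if
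$$\H^d(E)=0,\qquad d=2\,\frac{1+\alpha K}{1+K}.$$
He then constructed nonremovable Cantor sets of every dimension above $d$ \cite{C2}, and Clop and Uriarte-Tuero \cite{CU} reached $d$ itself. For bounded mappings the corresponding theory is found in \cite{A,ACMOU,TU} in the plane, and in \cite{I,IM} in space.

Much less is known about the second half. The sets in \cite{C2,CU} are specially designed, and so are Rickman's nonremovable Cantor sets in $\R^3$ \cite{R}. The paper \cite{C2} closes with the suggestion that any behaviour may occur at dimensions between $d$ and $1+\alpha$. The closest general result that we know is Bishop's theorem \cite{B}, by which every compact set of positive dimension has quasiconformal images of almost full dimension. In the plane it gives nonremovability for some $K$ and some H\"older exponent, but it does not identify the exponent. We obtain a complete characterization in all dimensions. Here and below, $\dim$ is Hausdorff dimension.

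\begin{theo}\label{main}
Let $n\geq2$ and $\alpha\in(0,1)$. A compact set $E\subset\R^n$ is removable for $\alpha$-H\"older continuous quasiregular mappings if and only if
$$\dim E\leq n\alpha.$$
More precisely, there are $c_n,C_n>0$ such that, for every $K\geq1$, the set $E$ is
\begin{enumerate}
\item removable for $\alpha$-H\"older continuous $K$-quasiregular mappings if $\dim E<n\alpha+c_n(1-\alpha)/K$;
\item not removable for them if $\dim E>n\alpha+C_nK^{-1/(2n)}$.
\end{enumerate}
\end{theo}

Part 1 is proved by known methods, and the new content is part 2. For a fixed $K$, let $D(\alpha,K)$ be the supremum of the dimensions of the planar compact sets that are removable for $\alpha$-H\"older continuous $K$-quasiregular mappings. Define $D(0,K)$ in the same way for bounded mappings. Thus $D(\alpha,1)=1+\alpha$, and $D(\alpha,K)\to2\alpha$ as $K\to\infty$ by Theorem~\ref{main}. Our second result gives the exact order at which $D$ leaves its classical value.

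\begin{theo}\label{plane}
There are absolute constants $c,C>0$ such that, for all $\alpha\in[0,1)$ and $K>1$,
$$c\,(1-\alpha)^3k^2\ \leq\ 1+\alpha-D(\alpha,K)\ \leq\ C\,k^2,\qquad k=\frac{K-1}{K+1}.$$
\end{theo}

So for each $K>1$ there is an interval of dimensions below $1+\alpha$ in which no set is removable. For example, every compact set of dimension greater than $1-ck^2$, whatever its geometry, carries the singularities of a bounded $K$-quasiregular mapping.

The method of \cite{C2} composes a Cauchy transform with a quasiconformal mapping. For Theorem~\ref{main} it meets two difficulties: the set is arbitrary, and there is no Cauchy transform in space. We start instead from a sense-reversing affine map of a cube, and repeatedly fold thin collars outwards, so that the part of the domain where orientation is reversed shrinks to a subset of $E$. Along the way the target is cut into boxes whose volumes follow a Frostman measure on $E$. This produces the exponent $\dim E/n$. The use of inversions to correct orientation comes from the weakly quasiregular examples of Iwaniec and Martin \cite{IM,IMb}; see also \cite{HZ}. The same exponent occurs, with no constraint on distortion, in the theorem of Keleti, M\'ath\'e and Zindulka on H\"older maps onto cubes \cite{KMZ}. For Theorem~\ref{plane} we do use a composition. The quasiconformal factor is chosen at random, and its average expansion is estimated with the reproducing kernel of the Hardy space of a polydisk.

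\section{Folding along a Measure}\label{folding}

Let $\|x\|=\max_i|x_i|$ and $\Q=[-1,1]^n$. A \emph{box} is a product of $n$ nondegenerate compact intervals. For a box $R$, we denote by $\lambda R$ the concentric dilate, by $e(R)$ the ratio of the longest side to the shortest, and we put $s(R)=|R|^{1/n}$. The affine map of $\Q$ onto $R$ with positive diagonal linear part is $A_R$. A \emph{flip} is a sense-reversing affine map of one box onto another. To \emph{cut} a box is to divide it in two by a hyperplane parallel to a face. In this section and the next, $c$ and $C$ depend only on $n$.

\begin{lemm}\label{collar}
Let $0<\eta\leq\frac12$, and let $F$ be a flip of $R$ onto $T$, where $e(R)\leq3$ and $e(T)\leq1/\eta$. Put $R'=(1-\eta)R$ and $T'=(1+\eta)T$. Cut $R'$ into $R_1,R_2$, each with at least a third of its volume. Consider one of the following cases.
\begin{itemize}
\item[(a)] $T'$ is cut into $T_1,T_2$, each of volume at least $\eta|T'|$. Put $S=R'$.
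\item[(b)] $T_1=T'$, and $R_2$ is discarded. Put $S=R_1$.
\end{itemize}
Then there is a Lipschitz map $\widetilde F:R\to T'$ which equals $F$ on $\partial R$, is a flip of each retained $R_i$ onto $T_i$, and satisfies almost everywhere on $R\setminus S$
\begin{equation}\label{collarest}
|D\widetilde F|\leq C\,\frac{\diam T}{\eta\,s(R)},\qquad |D\widetilde F|^n\leq C\eta^{-2n}J\widetilde F.
\end{equation}
\end{lemm}

\begin{proof}
After composing with $A_R$ and $A_T^{-1}$, we have $R=T=\Q$, and $F$ is a symmetry $U$ of $\Q$ with determinant $-1$. We first define maps $H_\tau:\partial\Q\to\partial\Q$ for $0\leq\tau\leq1$, with $H_0=U$.

In case (b), let $H_\tau=U$. In case (a), since $n\geq2$, some symmetry $V$ of $\Q$ with determinant $-1$ takes the normal of the first cut, pointing to $R_2$, to the normal of the second cut, pointing to $T_2$. Let $\Psi:\Q\to\Q$ change only the coordinate along this last normal, by a piecewise linear function with one break, so that $\Psi V$ maps $A_{R'}^{-1}(R_i)$ onto $A_{T'}^{-1}(T_i)$ for $i=1,2$. Both slopes lie in $[\eta,3]$. Choose a smooth path $U_\tau$, $0\leq\tau\leq\frac12$, of orthogonal matrices from $U$ to $V$. Only finitely many such paths are ever needed. Set
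$$H_\tau(\omega)=\begin{cases}U_\tau\omega/\|U_\tau\omega\|&0\leq\tau\leq\frac12,\\
(2-2\tau)V\omega+(2\tau-1)\Psi(V\omega)&\frac12\leq\tau\leq1.\end{cases}$$
In both cases $H_\tau(\omega)$ is $C$-Lipschitz in $(\tau,\omega)$, and $H_\tau$ is a sense-reversing bilipschitz map of $\partial\Q$. The modulus of its $(n-1)$-dimensional Jacobian is at least $c\eta$ in case (a), and is $1$ in case (b). The map $H_1$, being $\Psi V$ or $U$, is defined on all of $\Q$.

On $[0,1]\times\partial\Q$ consider
$$X(\tau,\omega)=(1-\tau)\omega+\tau A_S\omega,\qquad Y(\tau,\omega)=(1+\eta\tau)H_\tau(\omega),$$
and define $\widetilde F=Y\circ X^{-1}$ on $\Q\setminus S$ and $\widetilde F=(1+\eta)H_1\circ A_S^{-1}$ on $S$. The two formulas agree on $\partial S$, and they give the required boundary values and flips.

The map $X(\tau,\cdot)$ is affine, with diagonal entries in $[\frac16,1]$. Its image is the boundary of a box whose faces move inwards as $\tau$ grows, with speed $\eta$ in case (a) and with speeds in $[\eta,2]$ in case (b). Hence $X$ parametrizes the collar, $|DX^{-1}|\leq C/\eta$, and $|JX|$ is at most $\eta$ in case (a) and at most $2$ in case (b). The image of $Y(\tau,\cdot)$ is the boundary of a cube whose faces move outwards with speed $\eta$, so $|JY|\geq\eta|JH_\tau|$. Finally, $\widetilde F$ reverses both the normal direction and the orientation of the level surfaces, so it preserves orientation. In both cases we obtain
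$$|D\widetilde F|\leq C/\eta,\qquad J\widetilde F\geq c\eta\qquad\text{on }\Q\setminus S.$$
Returning to the original boxes multiplies the first bound by at most $C\diam T/s(R)$ and the second by $|T|/|R|$. Since $(\diam T)^n\leq C\eta^{1-n}|T|$, we get (\ref{collarest}).
\end{proof}

\begin{prop}\label{fold}
There are $\eta_0,C_0>0$, depending only on $n$, with the following property. Let $\nu$ be a probability measure supported in $\frac12\Q$, with $\nu(B(x,r))\leq C_\nu r^t$ for all balls. Let $0<\eta\leq\eta_0$ and $\alpha\in(0,1)$ satisfy $n\alpha\leq t-C_0\eta$. Then there are a compact set $E_0\subset\operatorname{supp}\nu$ and a mapping $f:\R^n\to\R^n$ such that:
\begin{enumerate}
\item $|E_0|=0$.
\item $f$ is bounded, and is not constant outside $\Q$.
\item $f$ is $K$-quasiregular on $\R^n\setminus E_0$, with $K\leq C_0\eta^{-2n}$.
\item $f\in\Lip_\alpha(\R^n)$.
\end{enumerate}
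\end{prop}

\begin{proof}
Put $q=(2/3)^{1/n}$ and $\Lambda=2/(1-q)$, and take $\eta_0=1/(24\Lambda)$. We construct a tree of boxes. Each box $R$ carries a target box $T$, a flip of $R$ onto $T$, and a nonzero measure $\nu_R\leq\nu$, in such a way that
\begin{equation}\label{invariant}
e(R)\leq3,\quad e(T)\leq1/\eta,\quad \operatorname{supp}\nu_R\subset R,\quad
\operatorname{dist}(\operatorname{supp}\nu_R,\partial R)\geq\Lambda\eta\,s(R).
\end{equation}
The root is $R=T=\Q$, with a coordinate reflection $U$ as its flip and with $\nu_\Q=\nu$.

Given $R$, cut $R'=(1-\eta)R$ by a hyperplane $H$ which meets a longest side perpendicularly in its middle third. The positions of $H$ fill an interval of length at least $s(R)/6$. By averaging, we may choose $H$ so that the slab $\{\operatorname{dist}(x,H)<\Lambda\eta s(R)\}$ has $\nu_R$-measure at most $12\Lambda\eta\|\nu_R\|$. Remove this slab, and let $\nu_{R_1},\nu_{R_2}$ be the parts of $\nu_R$ that remain in the two halves, with $\|\nu_{R_1}\|\geq\|\nu_{R_2}\|$. Put
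$$p_i=\frac{\|\nu_{R_i}\|}{\|\nu_{R_1}\|+\|\nu_{R_2}\|}.$$
If $p_2\geq\eta$, cut $T'=(1+\eta)T$ across a longest side into boxes of volumes $|T_i|=p_i|T'|$, and use case (a) of Lemma~\ref{collar}. If $p_2<\eta$, use case (b). The retained boxes are the children of $R$, and the lemma supplies their flips.

The children satisfy (\ref{invariant}). The bounds on $e$ persist because we always cut a longest side. Moreover,
$$c\,s(R)\leq s(R_i)\leq q\,s(R).$$
The faces of $R'$ are within $\frac32\eta s(R)$ of those of $R$, and $\Lambda-\frac32\geq\Lambda q$. This gives the required distance from the old faces, and the removed slab gives it from the new one.

In either case,
$$\frac{|T_i|}{\|\nu_{R_i}\|}\leq\frac{(1+\eta)^n}{(1-12\Lambda\eta)(1-\eta)}\,\frac{|T|}{\|\nu_R\|}\leq e^{C\eta}\frac{|T|}{\|\nu_R\|}.$$
A box of generation $g$ has $s(R)\leq2q^g$. Writing $\lesssim$ for inequalities whose constants may depend on $n$, $\eta$, $\alpha$ and $\nu$, we conclude that
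$$|T|\leq2^ne^{C\eta g}\,\nu(R)\lesssim s(R)^{t-C_0\eta}$$
for a suitable $C_0$. Since $e(T)\leq1/\eta$, it follows that
\begin{equation}\label{target}
\diam T'\lesssim s(R)^\alpha.
\end{equation}

Now start from the map that equals $Ux$ on $\Q$ and $Ux/\|x\|^2$ elsewhere. Outside $\Q$ its Jacobian is $\|x\|^{-2n}$ and its derivative is at most $C\|x\|^{-2}$, so it is Lipschitz and $C$-quasiregular there. For $0<r\leq1$, let $f_r$ be obtained from it by replacing $F$ with $\widetilde F$ in each box with $s(R)>r$, parents before children. There are finitely many such boxes, and each replacement preserves boundary values, so $f_r$ is continuous. The boxes at which we stop have $s(R)\geq cr$. By (\ref{collarest}) and (\ref{target}), the Lipschitz constant of $f_r$ is $\lesssim r^{\alpha-1}$.

The replacement in $R$ changes values only in the interior of $R$, and by at most $\diam T'$. The boxes containing a given point in their interiors form a nested chain. Therefore
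$$\|f_{r'}-f_r\|_\infty\lesssim\sum_{m\geq0}(q^mr)^\alpha\lesssim r^\alpha\qquad(r'<r),$$
and $f_r$ converges uniformly to a mapping $f$ as $r\to0$. Taking $r=|x-y|$ gives
$$|f(x)-f(y)|\leq2\|f-f_r\|_\infty+|f_r(x)-f_r(y)|\lesssim|x-y|^\alpha.$$
This proves 2 and 4.

Let $E_0$ be the set of points that belong to boxes of every generation. Each box meets $\operatorname{supp}\nu$, so $E_0\subset\operatorname{supp}\nu$. The boxes of generation $g$ have total volume at most $2^n(1-\eta)^{ng}$, so $|E_0|=0$. A point outside $E_0$ has a neighbourhood covered by the exterior of $\Q$ and the closures of finitely many collars $R\setminus S$. There $f$ is Lipschitz, and (\ref{collarest}) gives 3, after enlarging $C_0$.
\end{proof}

\begin{coro}\label{nonrem}
If $E\subset\R^n$ is compact and $\dim E>n\alpha+C_nK^{-1/(2n)}$, then some bounded $f\in\Lip_\alpha(\R^n)$ is $K$-quasiregular on $\R^n\setminus E$ and has no quasiregular extension to $\R^n$.
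\end{coro}

\begin{proof}
Put $\eta=(C_0/K)^{1/(2n)}$. If $C_n$ is large enough, the hypothesis and $\dim E\leq n$ force $\eta\leq\eta_0$ and $\dim E>t:=n\alpha+C_0\eta$. Rescale so that $E\subset\frac12\Q$. Frostman's lemma \cite{M} gives a measure on $E$ to which Proposition~\ref{fold} applies. A quasiregular extension of the resulting $f$ would be bounded and nonconstant on $\R^n$, against Liouville's theorem for quasiregular mappings \cite{IMb}.
\end{proof}

\section{The Critical Dimension}

The converse rests on an estimate below the natural exponent $n$, of the kind discovered by Iwaniec \cite{I}. We prove the version we need by Lipschitz truncation, following Lewis \cite{L} and Faraco and Zhong \cite{FZ}.

\begin{lemm}\label{below}
There is $c_n\in(0,\frac12]$ with the following property. Let $K\geq1$, $\varepsilon=c_n/K$, $\lambda>0$ and $\Phi(s)=s^n\min\{1,(\lambda/s)^\varepsilon\}$. Suppose that $G\in W^{1,n}(\R^n,\R^n)$ has compact support, and that $DG=A+h$ with $|A|^n\leq K\det A$ almost everywhere. Then
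$$\int\Phi(|DG|)\leq C(n,K)\int\Phi(|h|).$$
\end{lemm}

\begin{proof}
Let $u=|DG|$, let $m\geq u$ be its Hardy--Littlewood maximal function, and put $w=\min\{1,(\lambda/m)^\varepsilon\}$. Since $\Phi(s)s^{-3/2}$ increases and $\Phi(2s)\leq2^n\Phi(s)$, the maximal theorem gives $\int\Phi(m)\leq C\int\Phi(u)$. For $B\geq1$, we have $\Phi(u)\leq Bu^nw$ where $m\leq Bu$, and $\Phi(u)\leq B^{-3/2}\Phi(m)$ elsewhere. Taking $B=B(n)$ large,
\begin{equation}\label{weight}
\int\Phi(u)\leq C\int u^nw.
\end{equation}

For $\tau>0$, the first coordinate $G^1$ agrees almost everywhere on $\{m\leq\tau\}$ with a $C\tau$-Lipschitz function $v$. The Jacobian of $(v,G^2,\dots,G^n)$ has integral zero, so
$$\int_{\{m\leq\tau\}}JG\leq C\tau\int_{\{m>\tau\}}u^{n-1}.$$
Multiply by $\varepsilon\lambda^\varepsilon\tau^{-1-\varepsilon}$ and integrate over $\tau>\lambda$. This gives
\begin{equation}\label{jac}
\int w\,JG\leq C\varepsilon\int_{\{m>\lambda\}}\lambda^\varepsilon m^{n-\varepsilon}\leq C\varepsilon\int\Phi(u).
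\end{equation}

Where $|h|\leq cu/K$, with $c$ small, we have $|A|\geq u/2$ and $|JG-\det A|\leq Cu^{n-1}|h|$, so $u^n\leq2^{n+1}K\,JG$. Elsewhere $w|JG|\leq u^nw\leq\Phi(u)\leq C(n,K)\Phi(|h|)$. Thus, almost everywhere,
$$u^nw\leq2^{n+1}K\,w\,JG+C(n,K)\Phi(|h|).$$
Integrate, and use (\ref{weight}) and (\ref{jac}). If $K\varepsilon=c_n$ is small, the Jacobian term is absorbed in the left side.
\end{proof}

\begin{prop}\label{rem}
Let $d=n\alpha+c_n(1-\alpha)/K$. Every compact set $E\subset\R^n$ with $\H^d(E)=0$ is removable for $\alpha$-H\"older continuous $K$-quasiregular mappings.
\end{prop}

\begin{proof}
Let $f\in\Lip_\alpha(\R^n)$ be $K$-quasiregular off $E$, and put $p=n-\varepsilon$, so that $d=n-p(1-\alpha)<n$. By Vitali's lemma there are finitely many disjoint open balls $B_i=B(x_i,r_i)$, centred on $E$, with $r_1\geq r_2\geq\cdots$, such that the $3B_i$ cover $E$ and $\sum r_i^d$ is as small as we wish. Let $\chi_i:\R^n\to[0,1]$ be $1/r_i$-Lipschitz, equal to $1$ on $3B_i$ and to $0$ off $4B_i$. The functions
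$$\psi_i=\max_{j\leq i}\chi_j-\max_{j<i}\chi_j\qquad(\psi_1=\chi_1)$$
are nonnegative and $2/r_i$-Lipschitz, and vanish off $4B_i$. Their sum $\psi$ is at most $1$, and equals $1$ near $E$. Hence $g=(1-\psi)f+\sum\psi_if(x_i)$ belongs to $W^{1,n}_{loc}$, and
$$Dg=(1-\psi)Df+h_0,\qquad h_0=-\sum_i(f-f(x_i))\otimes\nabla\psi_i.$$
A point lies in boundedly many balls $4B_i$ of each dyadic size. As $\alpha<1$, the sum of $r_i^{\alpha-1}$ over the balls $4B_i$ containing it is comparable to its largest term. It follows that $\int|h_0|^p\leq C(n,\alpha,f)\sum r_i^d$. So, along a sequence of covers, $h_0\to0$ in $L^p$ and $g\to f$ uniformly. Also, $g$ is eventually equal to $f$ on each compact subset of $\R^n\setminus E$.

Let $\zeta\geq0$ be a test function. Apply Lemma~\ref{below} to $G=\zeta g$, with $A=\zeta(1-\psi)Df$. Since $\Phi(s)\leq\min\{s^n,\lambda^\varepsilon s^p\}$,
$$\limsup\int\Phi(|D(\zeta g)|)\leq C(n,K)\int|f|^n|\nabla\zeta|^n.$$
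The case $\lambda=1$ shows that $\zeta f\in W^{1,p}$. Since $|E|=0$, Fatou's lemma gives the same bound for $\int\Phi(|D(\zeta f)|)$, for every $\lambda$. Letting $\lambda\to\infty$, we find $f\in W^{1,n}_{loc}(\R^n)$. The distortion inequality holds almost everywhere, so $f$ is $K$-quasiregular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Parts 1 and 2 follow from Proposition~\ref{rem} and Corollary~\ref{nonrem}. If $\dim E\leq n\alpha$, part 1 applies for every $K$. If $\dim E>n\alpha$, part 2 applies for large $K$.
\end{proof}

\section{Small Distortion}

From now on $n=2$, and $D(z,r)$ is an open disk. We use three standard facts \cite{AIM}.
\begin{itemize}
\item Normalized quasiconformal solutions of the Beltrami equation exist and depend holomorphically on $\mu$. If $\mu$ has compact support, the principal solution $\phi(z)=z+O(1/z)$ satisfies, off that support,
$$\phi'(z)=1-\frac1\pi\int\frac{\mu(\zeta)}{(\zeta-z)^2}\,dA(\zeta)+O(\|\mu\|_\infty^2).$$
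\item If $f$ is quasiregular and $\phi$ is a quasiconformal solution of the same equation, then $f\circ\phi^{-1}$ is holomorphic.
\item A $K$-quasiconformal map of $\C$ and its inverse are quasisymmetric, with distortion function $\vartheta(s)=C_K\max\{s^K,s^{1/K}\}$.
\end{itemize}

We first expand an arbitrary finite configuration on average. The construction will then be iterated, in the manner of the fractal approximation of Carleson and Jones \cite{CJ}. Put $Q_0=[-\frac12,\frac12)^2$.

\begin{lemm}\label{block}
There are absolute constants $\kappa_0,c_1\in(0,1)$ and $C_1>1$ with the following property. Let $0<\kappa\leq\kappa_0$ and $\ell=2^{-L}\leq\frac1{16}$. Let $z_1,\dots,z_N$ be centres of dyadic squares of side $\ell$ in $Q_0$, at mutual distances at least $12\ell$. Then there is a quasiconformal map $\varphi:\C\to\C$ such that:
\begin{enumerate}
\item $\|\mu_\varphi\|_\infty\leq C_1\kappa$, and $\varphi$ is the identity off $D(0,4)$.
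\item $\varphi$ is complex affine on each $D(z_i,4\ell)$.
\item $\sum_i|\varphi'(z_i)|\geq C_1^{-1}N\,(N\ell^2)^{-c_1\kappa^2}\,\ell^{\kappa^4}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $F\subset[-1,1)^2$ be the union of the half-open squares of side $13\ell$ centred at the $z_i$. Its density in $[-1,1)^2$ is $d_0\leq43N\ell^2$. Let $M$ be the largest integer with $8^{M+1}d_0<1$. Then
\begin{equation}\label{M}
8^M\geq c\,(N\ell^2)^{-1}.
\end{equation}
If $M\leq0$ the identity map will do, so assume $M\geq1$.

For $1\leq m\leq M+1$, let $\mathcal S_m$ consist of the maximal squares in the dyadic subdivision of $[-1,1)^2$ in which $F$ has density greater than $8^md_0$, and let $\Omega_m$ be their union. These families are finite, and $F\subset\Omega_{M+1}\subset\dots\subset\Omega_1$. If $Q\in\mathcal S_m$ and $m\leq M$, the density of $F$ in $Q$ is at most $4\cdot8^md_0$, and therefore $|Q\cap\Omega_{m+1}|\leq\frac12|Q|$. Divide each such $Q$ into $10^4$ congruent squares $P$, and call the sets $P\setminus\Omega_{m+1}$ its \emph{pieces}. All the pieces $G_1,\dots,G_p$ are pairwise disjoint, and they miss $F$.

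For $w\in\D^p$, let $\phi_w$ be the principal solution with coefficient $\sum w_j\chi_{G_j}$. It is conformal on each $D(z_i,6\ell)$ and off $D(0,2)$. Fix $i$, and put
$$X(w)=\log\phi_w'(z_i),\qquad X(0)=0.$$
This function is holomorphic on $\D^p$. By Koebe's theorem $|\phi_w|\leq4$ on $D(0,2)$, so Cauchy's estimate gives $\Re X\leq A:=\log(1/\ell)$.

Let $Q\in\mathcal S_m$ contain $z_i$, with $m\leq M$, and let $s$ be its side. The squares $P$ that meet $D(z_i,s/10)$ cover less than a quarter of $Q$. So some other $P$ contains a piece $G_j$ of area at least $s^2/(4\cdot10^4)$. On this piece $|\zeta-z_i|\leq\sqrt2s$, and the argument of $(\zeta-z_i)^{-2}$ stays within $0.3$ of a fixed value. Hence
$$\left|\frac{\partial X}{\partial w_j}(0)\right|=\frac1\pi\left|\int_{G_j}\frac{dA(\zeta)}{(\zeta-z_i)^2}\right|\geq c_0$$
for an absolute $c_0\in(0,1)$. There is one such piece for each $m$. Thus there is a vector $u$, with $M$ entries of modulus one and all others zero, for which $\sum_ju_j\,\partial_jX(0)\geq c_0M$. By Carath\'eodory's inequality, the Taylor coefficients of $\zeta\mapsto X(\zeta u)$ have modulus at most $2A$. Therefore
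$$\Re X(\rho u)\geq c_0M\rho-4A\rho^2\qquad(0\leq\rho\leq\tfrac12).$$

Every $H$ in the Hardy space of $\D^p$ satisfies $\int_{\T^p}|H|^2\geq|H(a)|^2\prod_j(1-|a_j|^2)$, where the measure on the torus is normalized. Take $H(w)=\exp(X(\kappa w)/2)$ and $a=\delta u$, with $\delta=c_0\kappa/4$. We get
$$\int_{\T^p}|\phi_{\kappa w}'(z_i)|\geq\exp\left(c_0M\kappa\delta-4A\kappa^2\delta^2-2M\delta^2\right)\geq\exp\left(\tfrac18c_0^2\kappa^2M-A\kappa^4\right).$$
The vector $u$ depended on $i$, but the family $\phi_{\kappa w}$ does not. Summing over $i$ and using (\ref{M}), we find one $w\in\T^p$ for which $\phi=\phi_{\kappa w}$ satisfies 3.

It remains to arrange 1 and 2. For $|z-z_i|\leq5\ell$, the function
$$\lambda\mapsto\phi_{\lambda w}'(z)/\phi_{\lambda w}'(z_i)-1$$
is holomorphic on $\D$, vanishes at $0$, and is bounded by an absolute constant by Koebe's distortion theorem. By the Schwarz lemma it is $O(\kappa)$ at $\lambda=\kappa$. So, if $P_i$ is the first order Taylor polynomial of $\phi$ at $z_i$,
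$$\ell^{-1}|\phi-P_i|+|\phi'-P_i'|\leq C\kappa|\phi'(z_i)|\qquad\text{on }D(z_i,5\ell).$$
In the same way $|\phi-z|+|\phi'-1|\leq C\kappa$ for $3\leq|z|\leq4$. Use smooth cutoffs to pass from $\phi$ to $P_i$ across $4\ell<|z-z_i|<5\ell$, and from $\phi$ to the identity across $3<|z|<4$. For small $\kappa_0$, the resulting map $\varphi$ is quasiregular, with coefficient $O(\kappa)$. It is the identity near infinity, so it is a homeomorphism. Finally, $\varphi'(z_i)=\phi'(z_i)$.
\end{proof}

\begin{prop}\label{expand}
There is an absolute $c>0$ with the following property. Let $\alpha\in(0,1)$ and $K>1$, and let $E\subset\C$ be compact with $\dim E>1+\alpha-c(1-\alpha)^3k^2$. Then there are a $K'$-quasiconformal map $\phi:\C\to\C$ and a probability measure $\sigma$ on $E$ such that:
\begin{enumerate}
\item $K'\leq K$ and $\alpha K'<1$.
\item $\sigma(D(z,r))\leq C_E\,r^\alpha\diam\phi(D(z,r))$ for all disks, with $C_E$ independent of the disk.
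\end{enumerate}
\end{prop}

\begin{proof}
Let $\kappa=c'(1-\alpha)k$, with the absolute constant $c'$ so small that
$$\kappa\leq\kappa_0,\qquad C_1\kappa\leq\min\{k,\tfrac12(1-\alpha)\},\qquad\kappa^2\leq\tfrac12c_1(1-\alpha).$$
Then $K'=\frac{1+C_1\kappa}{1-C_1\kappa}$ satisfies 1. Put $\beta=c_1\kappa^2$ and $t=1+\alpha-\frac14\beta(1-\alpha)$, so that
$$t':=t+\beta(2-t)-\kappa^4>1+\alpha.$$
We choose $c$ so that the hypothesis reads $\dim E>t$. Assume $E\subset Q_0$, and take a probability measure $\nu$ on $E$ with $\nu(D(z,r))\leq C_Er^t$. Let $\ell=2^{-L}$, with $L$ large.

We select a tree of squares, starting from $Q_0$. Divide a selected square $Q$ into $4^L$ congruent squares, and sort these into $144$ classes according to their row and column modulo $12$. One class carries mass at least $\nu(Q)/144$. List its masses in decreasing order. Comparison with the harmonic series gives $N=N(Q)$ such that each of the first $N$ squares has mass at least $\nu(Q)/(CLN)$. These are the children of $Q$. Along a branch $Q_0\supset Q_1\supset\dots\supset Q_g$ we then have
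\begin{equation}\label{branch}
\prod_{j<g}N(Q_j)^{-1}\leq(CL)^g\,\nu(Q_g)\leq C_E(CL)^g\ell^{gt}.
\end{equation}

For $Q$ of generation $g$, let $D_Q$ be the concentric disk of radius $4\ell^g$. Let $\varphi_Q$ be the map that Lemma~\ref{block} associates to the children of $Q$, rescaled from $Q_0$ to $Q$. It is the identity off $D_Q$ and is complex affine on the disks of the children. The disks of one generation are disjoint. Let $\phi_0$ be the identity, and let $\phi_{g+1}$ equal $\phi_g\circ\varphi_Q$ on each disk $D_Q$ of generation $g$ and $\phi_g$ elsewhere. By induction, $\phi_g$ is complex affine on the disks of generation $g$. So distortion does not accumulate, and every $\phi_g$ is $K'$-quasiconformal. Let $\phi$ be a locally uniform limit of a subsequence. Along a branch, put $a_j=|\varphi_{Q_{j-1}}'|$, evaluated at the centre of $Q_j$. Then
$$\diam\phi(D_{Q_g})=8\,\ell^ga_1\cdots a_g.$$

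Define $\sigma$ by distributing the mass of each square among its children in proportion to these derivatives. Since all selected squares have positive $\nu$-measure, $\sigma$ is supported in $E$. By Lemma~\ref{block}, the sum of the derivatives over the children of $Q$ is at least $C_1^{-1}N(Q)^{1-\beta}\ell^{-2\beta+\kappa^4}$. With (\ref{branch}), this gives
$$\sigma(\overline{Q_g})\leq C_E(CL)^g\ell^{gt'}a_1\cdots a_g\leq C_E\,\ell^{g\alpha}\diam\phi(D_{Q_g}),$$
provided $L$ is so large that $CL\,\ell^{t'-1-\alpha}\leq1$. A disk of radius $r\in(\ell^{g+1},\ell^g]$ meets boundedly many squares of generation $g$, so 2 follows by quasisymmetry, with a larger constant. For $r>1$ it is immediate, because $\sigma$ has mass one.
\end{proof}

\begin{coro}\label{lower}
Under the hypotheses of Proposition~\ref{expand}, some bounded $f\in\Lip_\alpha(\C)$ is $K$-quasiregular on $\C\setminus E$ and has no quasiregular extension to $\C$.
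\end{coro}

\begin{proof}
Let $\tau=\phi_*\sigma$, $h(w)=\int(w-\zeta)^{-1}d\tau(\zeta)$ and $f=h\circ\phi$. Take $z\neq z'$, and write $r=|z-z'|$, $w=\phi(z)$, $w'=\phi(z')$ and $\delta=|w-w'|$. For $s>0$, let $D(z,\rho)$ be the smallest disk centred at $z$ that contains $\phi^{-1}(D(w,s\delta))$. By quasisymmetry, $\rho\leq\vartheta(s)r$ and $\diam\phi(D(z,\rho))\leq Cs\delta$, where $\vartheta$ corresponds to $K'$. Hence
$$\tau(D(w,s\delta))\leq C\,s\delta\,r^\alpha\vartheta(s)^\alpha,$$
and the same holds at $w'$. In particular the integral defining $h$ converges everywhere. Summing over dyadic annuli,
$$\aligned
|h(w)-h(w')|&\leq\int_{D(w,2\delta)}\left(\frac1{|\zeta-w|}+\frac1{|\zeta-w'|}\right)d\tau+2\delta\int_{\C\setminus D(w,2\delta)}\frac{d\tau}{|\zeta-w|^2}\\
&\leq Cr^\alpha\Big(\sum_{j\leq2}2^{j\alpha/K'}+\sum_{j\geq1}2^{j(\alpha K'-1)}\Big).
\endaligned$$
Both series converge, so $f\in\Lip_\alpha(\C)$. The function $h$ is holomorphic off $\phi(E)$, and $wh(w)\to1$ at infinity. So $f$ is $K$-quasiregular off $E$, bounded, and nonconstant near infinity. By Liouville's theorem it has no quasiregular extension.
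\end{proof}

A gain of order $k^2$ cannot be improved, and the reason is the one behind the quadratic bounds for the dimension of quasicircles \cite{BP,MV,S,PS}. We use the elementary midpoint form of that argument.

\begin{prop}\label{product}
There is an absolute $C$ such that, if $\alpha\in[0,1)$ and $0<Ck^2<1$, some compact set of dimension at least $1+\alpha-Ck^2$ is removable for $\alpha$-H\"older continuous $K$-quasiregular mappings, or for bounded ones if $\alpha=0$.
\end{prop}

\begin{proof}
We may assume $k\leq\frac12$. Let $\phi:\C\to\C$ be $K$-quasiconformal, and let $\phi_\lambda$ be the normalized solution with coefficient $\lambda\mu_\phi/k$. For a segment $[a,b]$ with midpoint $m$, the function
$$w(\lambda)=\frac{\phi_\lambda(m)-\phi_\lambda(a)}{\phi_\lambda(b)-\phi_\lambda(a)}$$
is holomorphic on $\D$, omits $0$ and $1$, and has $w(0)=\frac12$. Schottky's theorem and the Schwarz lemma give $|w(k)-\frac12|\leq C'k$. Since $|w|^2+|1-w|^2=\frac12+2|w-\frac12|^2$, we obtain
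$$|\phi(m)-\phi(a)|^2+|\phi(b)-\phi(m)|^2\leq2^{\gamma-1}|\phi(b)-\phi(a)|^2,\qquad\gamma=C''k^2,$$
with $C''$ absolute. Divide $[a,b]$ into $2^j$ equal segments $I$, and let $\Delta_I$ be the distance between the images of the endpoints of $I$. By iteration,
\begin{equation}\label{squares}
\sum_I\Delta_I^2\leq2^{j(\gamma-1)}|\phi(b)-\phi(a)|^2.
\end{equation}

Take $C\geq2C''$, so that $\gamma<\frac12$. Let $E=E_1\times E_2$, where $E_1,E_2\subset[0,1]$ are regular self-similar Cantor sets of dimensions $\alpha$ and $1-2\gamma$. If $\alpha=0$, let $E_1$ be a point. Then $\dim E=1+\alpha-2\gamma$. The set $E$ is covered by closed dyadic squares $Q$ of side $2^{-j}$, arranged in $O(2^{j\alpha})$ columns of $O(2^{j(1-2\gamma)})$ squares each. By quasisymmetry, $\diam\phi(Q)$ is comparable to $\Delta_I$, where $I$ is the left side of $Q$. Applying (\ref{squares}) and the Cauchy--Schwarz inequality in each column,
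\begin{equation}\label{content}
2^{-j\alpha}\sum_Q\diam\phi(Q)\leq C_\phi\,2^{-j\gamma/2}\longrightarrow0.
\end{equation}

Now let $f$ be $K$-quasiregular off $E$. Extend its Beltrami coefficient by zero, and write $f=h\circ\phi$, with $h$ holomorphic off $\phi(E)$. If $\alpha=0$, then $\phi(E)$ has zero length by (\ref{content}), and Painlev\'e's theorem removes it for bounded $h$.

If $\alpha>0$ and $f\in\Lip_\alpha(\C)$, cover each $\phi(Q)$ by at most four closed dyadic squares that meet it and have comparable diameter. Keep only the maximal squares $S$ so obtained. By quasisymmetry $\diam\phi^{-1}(S)=O(2^{-j})$, so the oscillation of $h$ on $S$ is $O(2^{-j\alpha})$. For a rectangle $T$ with sides parallel to the axes, Cauchy's theorem gives
$$\left|\int_{\partial T}h\,dz\right|\leq\sum_S\left|\int_{\partial(S\cap T)}h\,dz\right|\leq C_f\,2^{-j\alpha}\sum_Q\diam\phi(Q).$$
The right side tends to zero, so $h$ is entire by Morera's theorem.
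\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane}]
For $\alpha>0$, the first inequality is Corollary~\ref{lower}. The mappings constructed there are bounded, so the case $\alpha=0$ follows on letting $\alpha\to0$. The second inequality is Proposition~\ref{product} for small $k$, and is trivial otherwise once $C$ is enlarged.
\end{proof}

Theorem~\ref{main} also has a consequence for mappings of finite distortion, that is, mappings $f\in W^{1,1}_{loc}$ with $Jf\in L^1_{loc}$ and $|Df|^n\leq K_f\,Jf$ for some function $K_f$ which is finite almost everywhere. In \cite{C2} the following was obtained for particular planar Cantor sets.

\begin{coro}
For every compact $E\subset\R^n$ with $\dim E>n\alpha$, some $f\in\Lip_\alpha(\R^n)$ is quasiregular on $\R^n\setminus E$ but is not a mapping of finite distortion on $\R^n$.
\end{coro}

\begin{proof}
The mapping of Corollary~\ref{nonrem} satisfies $|Df|^n\leq K\,Jf$ outside the null set $E_0$. If it had finite distortion, it would belong to $W^{1,n}_{loc}$, and so it would be quasiregular.
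\end{proof}

We end with what remains open when $K$ is fixed. Subsets of removable sets are removable, so by \cite{C2} both removable and nonremovable planar sets occur at each dimension strictly between $d=2\frac{1+\alpha K}{1+K}$ and $D(\alpha,K)$. Dimension alone cannot decide in that range, and we do not offer a criterion there. Also, while Theorem~\ref{plane} gives the exact order of $1+\alpha-D(\alpha,K)$, for large $K$ we only know that
$$\frac{2(1-\alpha)}{K+1}\leq D(\alpha,K)-2\alpha\leq\frac{C}{K^{1/4}}.$$
It would be interesting to know whether the left side gives the true order.

\end{document}
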